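\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\cO{{\mathcal O}}
\def\cE{{\mathcal E}}
\def\cN{{\mathcal N}}
\def\m{{\mathfrak m}}
\def\p{{\mathfrak p}}
\def\q{{\mathfrak q}}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Img}{Im}
\DeclareMathOperator{\tr}{tr}

\title[Class groups of rational singularities]
{Finite generation of class groups of rational singularities in arbitrary characteristic}
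\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that an excellent normal local ring has a finitely generated divisor class group if it satisfies $(S_3)$ and has rational singularities in codimension two.
This applies to strongly $F$-regular rings, as was conjectured, and also to $F$-rational rings and to splinters of mixed characteristic.
\end{abstract}

\maketitle

\section{Introduction}
Let $R$ be an excellent normal local ring and $\Cl(R)$ its divisor class group.
If $R$ is a rational singularity of dimension two, then $\Cl(R)$ is finite by a theorem of Lipman \cite{Lip69}.
In higher dimension the group can be infinite, but for complex analytic rational singularities it is still finitely generated (\cite{Sto}, see also \cite{Fle}).
In positive characteristic, the following has been expected.

\begin{conj}[cf.~\cite{Pol}, \cite{Mar}]\label{conj}
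If $R$ is an $F$-finite strongly $F$-regular local ring, then $\Cl(R)$ is finitely generated.
\end{conj}

For such a ring, Carvajal-Rojas \cite{Car} bounded the order of each torsion class, Polstra \cite{Pol} proved that the torsion subgroup is finite, and Martin \cite{Mar} bounded the order of this subgroup by the reciprocal of the $F$-signature.
Cai, Lee, Ma, Schwede and Tucker \cite{CLMST} obtained a bound on torsion for BCM-regular rings of mixed characteristic.
The classical way to control the whole group is the local Picard scheme of Boutot \cite{Bou} (see also \cite{Kol}).
It requires a base field, and the finite generation of its group of components is deduced from a resolution of singularities.

In this paper, we prove Conjecture \ref{conj} under a much weaker assumption, which makes sense in every characteristic.
Resolution of singularities is used only in dimension two.

\begin{thm}[Theorem \ref{main'}]\label{main}
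Let $R$ be an excellent normal local ring satisfying Serre's condition $(S_3)$.
Assume that $R_\p$ is a rational singularity for every prime $\p$ of height two.
Then $\Cl(R)$ is finitely generated.
\end{thm}

\begin{cor}[Corollary \ref{cor'}]\label{cor}
Let $R$ be an excellent local ring with a dualizing complex.
If $R$ is pseudo-rational, or $F$-rational, or a splinter of positive residue characteristic, then $\Cl(R)$ is finitely generated.
In particular, Conjecture \ref{conj} holds.
\end{cor}

The proof of Theorem \ref{main} has two parts.
In the first, Gabber's weak local uniformization replaces a resolution.
It yields a projective, possibly singular, alteration $Y$ of $\Spec R$ and a group $G$ of Weil divisors on $\Spec R$, with finitely generated quotient, whose members give numerically trivial line bundles on $Y$ (Proposition \ref{model}).
In the second part, we show that $G$ has finite image in $\Cl(R)$.
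The difficulty is that $G$ does not come with a parameter space of finite type, since the singularity need not be isolated and there may be no base field.
We deal with it by the following finiteness theorem.

\begin{thm}[Theorem \ref{finite'}]\label{finite}
Let $R$ be a Noetherian local ring, $W$ a closed subscheme of a projective space over $R$, and $U\subset W$ an open subset such that
\begin{equation}\label{star}
\begin{gathered}
H^0(U,\cO_U)=R,\qquad H^1(U,\cO_U)=0,\\
H^0(U,\cO_U(j))\ \text{is a finite $R$-module for every $j\geq 0$.}
\end{gathered}
\end{equation}
Let $\pi\colon Y\to W$ be a finite morphism which is faithfully flat over $U$.
Then there are only finitely many $L\in\Pic(U)$ such that $\pi^*L$ extends to a line bundle on $Y$ which is numerically trivial on the closed fiber of $Y\to\Spec R$.
\end{thm}

When $R$ is a field and $U=W=Y$, this is the finiteness of $\Pic^\tau(W)$ for $H^1(W,\cO_W)=0$.
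In general, we describe the line bundles in question by matrices satisfying one fixed system of equations, and take a limit of these matrices in an ultrapower of $R$.
The vanishing of $H^1(U,\cO_U)$ implies that the limit line bundle is defined over $R$, and that it is isomorphic to almost all members of the sequence.

The same argument has a global consequence.
For varieties over an algebraically closed field, the openness of the $\Q$-factorial locus is due to Boissi\`ere, Gabber and Serman \cite{BGS}.

\begin{thm}[Theorem \ref{global'}]\label{global}
Let $X$ be a Noetherian excellent normal integral scheme which satisfies $(S_3)$ and has rational singularities in codimension two.
Then the group of Weil divisors on $X$ modulo $\Q$-Cartier divisors is free of finite rank, and the $\Q$-factorial locus of $X$ is open.
\end{thm}

We collect known results in \S 2 and construct the alteration $Y$ in \S 3.
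Theorem \ref{finite} is proved in \S 4, which is independent of \S 3.
The results on class groups are deduced in \S 5.

\vspace{15pt}
{\bf Notation and Terminology.}
\begin{itemize}
\item $\Div(X)$ is the group of Weil divisors on a normal integral scheme $X$.
\item For an $R$-scheme $U$ and an $R$-algebra $S$, we put $U_S=U\times_R S$. If $U$ is quasi-projective and $S$ is flat, then the cohomology of a quasi-coherent sheaf on $U$ commutes with this base change. In particular, \eqref{star} is preserved.
\item $\mathcal F(j)$ is the twist of a sheaf $\mathcal F$ by $\cO(j)$, or by its pullback.
\item Vectors are columns, and $a^{\mathsf T}$ is the transpose of $a$.
\end{itemize}

\section{Preliminaries}

\subsection{Rational singularities}
Every excellent reduced Noetherian scheme of dimension two has a resolution \cite{Lip78}.
An excellent normal local ring of dimension two is a \emph{rational singularity} if $H^1(W,\cO_W)=0$ for one, equivalently every, resolution $W$ (\cite[\S 1]{Lip69}).

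\begin{defn}
An excellent normal domain $A$ is \emph{$1$-rational} if it satisfies $(S_3)$ and $A_\p$ is a rational singularity for every prime $\p$ of height two.
\end{defn}

\begin{lem}\label{examples}
The rings in Corollary \ref{cor} are $1$-rational.
\end{lem}

\begin{proof}
Excellent $F$-rational local rings are pseudo-rational by \cite{Smi}.
So are the splinters in the statement, by \cite{Bha} and \cite[\S 6]{BMP}.
Let $R$ be pseudo-rational. It is normal and Cohen--Macaulay by definition.
By local duality, the remaining condition says that $\rho_*\omega_W=\omega_R$ for every normalized blow-up $\rho\colon W\to\Spec R$.
This passes to each $R_\p$, because every ideal of $R_\p$ comes from $R$.
Finally, in dimension two, pseudo-rational singularities are rational.
See \cite[\S\S 2, 4]{LT} for these facts.
\end{proof}

\subsection{Numerically trivial line bundles}
We use the theorem of the base and Fujita's vanishing theorem in the following form.

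\begin{thm}[{\cite[Theorems 3.6 and 1.5]{Kee}}]\label{keeler}
Let $Y$ be a projective scheme over a Noetherian ring $A$, with an ample line bundle $\cO_Y(1)$.
\begin{enumerate}
\item The quotient of $\Pic(Y)$ by the subgroup of line bundles which are numerically trivial on every fiber over $\Spec A$ is finitely generated.
\item For every coherent sheaf $\mathcal F$, there is $m_0$ such that
$H^i(Y,\mathcal F\otimes\cN(j))=0$ for all $i>0$, all $j\geq m_0$ and all line bundles $\cN$ which are nef over $A$.
\end{enumerate}
\end{thm}

If $A$ is local, then a line bundle which is nef on the closed fiber is nef over $A$, by the openness of ampleness.

\subsection{Ultrapowers}\label{ultra}
We refer to \cite{Sch} for details.
Fix a non-principal ultrafilter on the positive integers, and say that a property holds for \emph{almost all} $n$ if it holds on a member of the ultrafilter.
The ultrapower of a ring or a module $M$ is denoted by $M^*$.
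If $T$ is a Noetherian ring, then $M^*=M\otimes_TT^*$ for every finite $T$-module $M$, and $T^*$ is flat over $T$.

Let $(R,\m,k)$ be a complete Noetherian local ring with $k$ algebraically closed, and put
\[
R_\sharp=R^*\Big/\bigcap_{N}\m^NR^*.
\]
This is a complete Noetherian local ring, flat over $R$, with $R_\sharp/\m^NR_\sharp=(R/\m^N)^*$ (\cite[Chapter 8]{Sch}).
For a finite $R$-module $M$, put $M_\sharp=M\otimes_RR_\sharp$.
The image of a sequence $(v_n)$ under the surjection $M^*\to M_\sharp$ is called its \emph{limit}.
The limit lies in $\m^NM_\sharp$ if and only if $v_n\in\m^NM$ for almost all $n$.
Limits commute with linear and bilinear maps of finite modules.

\begin{lem}\label{popescu}
$R_\sharp$ is a filtered colimit of smooth $R$-algebras.
\end{lem}

\begin{proof}
The flat local map $R\to R_\sharp$ has closed fiber $k^*$, which is separable over $k$.
Hence it is formally smooth for the $\m$-adic topology.
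Since $R$ is excellent, the map is regular by Andr\'e's theorem \cite{And}.
A regular map of Noetherian rings is a filtered colimit of smooth maps by Popescu's theorem \cite{Pop}.
\end{proof}

\begin{lem}\label{flat}
Let $\Lambda=R/\m^N$ and let $T$ be a $\Lambda$-algebra of finite type.
Then $T\otimes_\Lambda\Lambda^*\to T^*$ is flat.
\end{lem}

\begin{proof}
Write $T$ as a quotient of a polynomial ring $\Lambda[y]$ in finitely many variables.
The map is a base change of $\Lambda^*[y]\to\Lambda[y]^*$.
These two rings are flat over $\Lambda$, and modulo the nilpotent ideal $\m$ we get $k^*[y]\to k[y]^*$, which is flat by \cite[Theorem 1.1]{DS}.
The assertion follows from the fiberwise criterion of flatness for a nilpotent ideal, which needs no finiteness assumption.
\end{proof}

\section{Local uniformization}

The following is the form of Gabber's theorem that we need.

\begin{thm}[Gabber]\label{gabber}
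Let $X$ be a Noetherian excellent integral scheme.
Then there are a proper surjective generically finite morphism $Y^0\to X$ with $Y^0$ integral, a finite open covering $Y^0=\bigcup_iY^0_i$, and dominant $X$-morphisms $Y^0_i\to X_i$, where each $X_i$ is a regular integral scheme of finite type over $X$.
\end{thm}

\begin{proof}
By \cite[Expos\'e VII, Th\'eor\`eme 1.1]{ILO}, $X$ is covered by finitely many regular connected schemes $X_i$ for the alteration topology.
By \cite[Expos\'e II, Th\'eor\`eme 3.2.1]{ILO}, this covering is refined by a Zariski covering of an alteration.
\end{proof}

\begin{prop}\label{model}
Let $A$ be a $1$-rational domain and $X=\Spec A$.
Then there are a blow-up $\rho\colon W\to X$, a closed subset $Z\subset X$ of codimension at least three, a finite surjective morphism $\pi\colon Y\to W$, and a subgroup $G\subset\Div(X)$ with the following properties.
\begin{enumerate}
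\item $U=\rho^{-1}(X\setminus Z)$ is regular and satisfies \eqref{star} over $A$.
\item $\pi$ is flat over $U$.
\item $\Div(X)/G$ is finitely generated.
\item If $D\in G$ and $D_U$ is its strict transform on $U$, then $\pi^*\cO_U(D_U)$ extends to a line bundle on $Y$ which is numerically trivial on every fiber over $X$.
\end{enumerate}
\end{prop}

\begin{proof}
First, we construct $W$ and $Y$.
Take $Y^0\to X$ as in Theorem \ref{gabber}.
By the flattening theorem \cite[I, 5.2.2]{RG}, there is a non-zero ideal $I_1\subset A$ such that the strict transform $Y^1$ of $Y^0$ is flat, hence finite, over the blow-up $W^1$ of $I_1$.
The locus where $A$ is singular or $I_1$ is not invertible is closed of codimension at least two, so it contains only finitely many primes $\p$ of height two.
For each of them, choose a resolution of $\Spec A_\p$ on which $I_1$ becomes invertible.
By the negative definiteness of the intersection matrix, it carries an effective exceptional divisor whose negative is ample.
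Thus it is the blow-up of $Q_\p A_\p$ for some $\p$-primary ideal $Q_\p\subset A$.

Let $W$ be the blow-up of $I=I_1\prod_\p Q_\p$, with $\cO_W(1)=I\cO_W$.
It dominates $W^1$ and is regular over every prime of height at most two.
Let $Y$ be the normalization of the integral scheme $Y^1\times_{W^1}W$.
It is finite over $W$ and dominates $Y^0$.
At a point of $W$ over a prime of height at most two, $\pi_*\cO_Y$ is a reflexive module over a regular local ring of dimension at most two, so it is free.

Let $Z$ be the union of the support of $R^1\rho_*\cO_W$ and the images of the singular locus of $W$ and of the non-flat locus of $\pi$.
This is a closed subset.
It contains no prime of height at most two, since $A$ has rational singularities in codimension two.
By $(S_3)$, we have $H^i_Z(A)=0$ for $i\leq 2$.
Since $\rho_*\cO_W=\cO_X$, we obtain $H^0(U,\cO_U)=A$ and
\[
H^1(U,\cO_U)=H^1(X\setminus Z,\cO_X)=H^2_Z(A)=0.
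\]
For $j\geq0$, the inclusion $\cO_U(j)\subset\cO_U$ shows that $H^0(U,\cO_U(j))$ is an ideal of $A$.
This proves (1) and (2).

Next, we construct $G$.
Let $V\subset X\setminus Z$ be a dense open subset over which $\rho$ is an isomorphism, and let $Y_i\subset Y$ be the preimage of $Y^0_i$.
For $D\in\Div(X)$, the divisor $D|_V$ is Cartier.
Let $D_Y$ be the closure in $Y$ of its pullback.
Similarly, take the closure in $X_i$ of the pullback of $D|_V$.
It is Cartier because $X_i$ is regular, and we denote its pullback to $Y_i$ by $D_i$.
The Cartier divisors $D_i$ on $Y_i$ and $\pi^*D_U$ on $\pi^{-1}(U)$ depend additively on $D$, and they agree with $D_Y$ over $V$.

Only finitely many prime divisors of $Y$ lie over $X\setminus V$.
The coefficients of all the $D_i$ and of $\pi^*D_U$ along them define a homomorphism from $\Div(X)$ to a free abelian group of finite rank.
Let $G'$ be its kernel.
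For $D\in G'$, we have
\[
D_Y|_{Y_i}=D_i,\qquad D_Y|_{\pi^{-1}(U)}=\pi^*D_U.
\]
Therefore $D_Y$ is Cartier, and $\cO_Y(D_Y)$ extends $\pi^*\cO_U(D_U)$.
Let $G\subset G'$ consist of those $D$ for which $\cO_Y(D_Y)$ is numerically trivial on every fiber over $X$.
Then (4) holds, and $G'/G$ is finitely generated by Theorem \ref{keeler} (1). This gives (3).
\end{proof}

\section{Bounded sets of line bundles}

Throughout this section, $(R,\m,k)$ is a Noetherian local ring, and $U\subset W$ are as in Theorem \ref{finite}.
We put $B_j=H^0(U,\cO_U(j))$.

\subsection{Presentations}

\begin{lem}\label{descent}
Let $S$ be a local ring which is flat over $R$.
A line bundle $L$ on $U_S$ is trivial if and only if the pairing
\[
H^0(U_S,L)\times H^0(U_S,L^{-1})\to H^0(U_S,\cO)=S
\]
takes a unit value.
If $S\to S'$ is a flat local map, then $\Pic(U_S)\to\Pic(U_{S'})$ is injective.
\end{lem}

\begin{proof}
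Two sections whose product is a unit vanish nowhere, which gives the first assertion.
The ideal generated by the values of the pairing commutes with flat base change, which gives the second.
\end{proof}

\begin{defn}
Let $S$ be a Noetherian flat $R$-algebra and $L$ a line bundle on $U_S$.
A \emph{presentation} of $L$ consists of integers $m\geq0$ and $r\geq1$, vectors
\[
a\in H^0(U_S,L(m))^r,\qquad b\in H^0(U_S,L^{-1}(m))^r,
\]
and $r\times r$ integer matrices $P_1,\dots,P_t$ such that the sections
\[
c_j=b^{\mathsf T}P_ja\in B_{2m}\otimes_RS\qquad(1\leq j\leq t)
\]
have no common zero.
Its \emph{type} is $(m,r,(P_j),(c_j))$, and its \emph{matrix} is $\Xi=ab^{\mathsf T}$, which has entries in $B_{2m}\otimes_RS$.
A subset of $\Pic(U)$ is \emph{bounded} if all of its members have presentations of one and the same type.
\end{defn}

We emphasize that the sections $c_j$ are part of the type.

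\begin{rmk}\label{operations}
\begin{enumerate}
\item Every line bundle has a presentation. Indeed, for large $m$ we can take generating sections $a$ and $b$, and let the $P_j$ be the matrix units.
\item Exchanging $a$ and $b$ and transposing the $P_j$, we get a presentation of $L^{-1}$ with the same $c_j$.
The Kronecker product of presentations of $L$ and $L'$ is a presentation of $L\otimes L'$, whose type depends only on the two given types.
\item The $2\times2$ minors of $\Xi$ vanish, and $\tr(P_j\Xi)=c_j$.
Conversely, every matrix $\Xi$ with entries in $B_{2m}\otimes_RS$ satisfying these equations is the matrix of a presentation of the given type.
Indeed, near each point some entry of $\Xi$ is invertible.
Hence the image of $\Xi\colon\cO(-m)^r\to\cO(m)^r$ is a line subbundle, which we call $L^{-1}$, and the factorization through the image gives $b$ and $a$.
\end{enumerate}
\end{rmk}

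Given a presentation, put $\Theta_j=c_j\cdot\mathrm{id}-\Xi P_j$, and consider the finite $R$-modules
\[
M_0=B_m^{\,r},\qquad M_1=B_{3m}^{\,rt},\qquad M_2=B_{5m}^{\,rt^2}.
\]
We define maps
\begin{equation}\label{complex}
M_0\otimes_RS\xrightarrow{\ \Phi\ }M_1\otimes_RS\xrightarrow{\ \Psi\ }M_2\otimes_RS
\end{equation}
by $\Phi(v)=(\Theta_jv)_j$ and $\Psi((w_j)_j)=(c_jw_l-\Theta_lw_j)_{j,l}$.

\begin{lem}\label{exact}
The sequence \eqref{complex} is a complex with $\Ker\Phi=a\cdot H^0(U_S,L^{-1})$.
It is exact if $L$ is trivial.
\end{lem}

\begin{proof}
We have $\Theta_ja=0$, and hence $\Theta_l\Theta_j=c_j\Theta_l$.
Thus the same formulas define a complex of sheaves
\[
0\to L^{-1}\xrightarrow{\ a\ }\cO(m)^r\xrightarrow{\ \Phi\ }\cO(3m)^{rt}\xrightarrow{\ \Psi\ }\cO(5m)^{rt^2}.
\]
It is exact.
Indeed, $a$ vanishes nowhere, and on the open set where $c_j$ is invertible, $\Phi(v)=0$ implies $v=a\cdot(b^{\mathsf T}P_jv/c_j)$, while $\Psi(w)=0$ implies $w=\Phi(w_j/c_j)$.
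Taking global sections, we get the formula for $\Ker\Phi$, and the homology of \eqref{complex} embeds in $H^1(U_S,L^{-1})$.
If $L$ is trivial, this group is zero by \eqref{star}.
\end{proof}

The next lemma is a variant of Danilov's results on class groups of power series rings \cite{Dan}.

\begin{lem}\label{series}
Let $S=R[[s_1,\dots,s_d]]$ and let $L$ be a line bundle on $U_S$.
If the restriction of $L$ to $s_1=\dots=s_d=0$ is trivial, then $L$ is trivial.
\end{lem}

\begin{proof}
Choose a presentation of $L$, and let $J=(s_1,\dots,s_d)$.
Modulo $J$, it is a presentation of $\cO_U$, so the reduction $(\overline\Phi,\overline\Psi)$ of \eqref{complex} is exact.
Suppose that $v\in M_0\otimes_RS$ satisfies $\Phi(v)\equiv0$ modulo $J^i$, where $i\geq1$.
Since $\Psi\Phi(v)=0$, the coefficients of the monomials of degree $i$ in $\Phi(v)$ lie in $\Ker\overline\Psi=\Img\overline\Phi$.
Changing $v$ by terms of degree $i$, we can therefore achieve $\Phi(v)\equiv0$ modulo $J^{i+1}$.
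By $J$-adic completeness, $\Ker\Phi\to\Ker\overline\Phi$ is surjective.
In other words, every section of $L^{-1}$ modulo $J$ lifts to $U_S$.
The same holds for $L$.
Lifting two mutually inverse sections, we conclude by Lemma \ref{descent}.
\end{proof}

\subsection{Limits of line bundles}
In this subsection, $R$ is complete and $k$ is algebraically closed. We use the notation of \S\ref{ultra}.

\begin{lem}\label{constant}
Every line bundle on $U_{R_\sharp}$ is the pullback of a line bundle on $U$.
\end{lem}

\begin{proof}
By Lemma \ref{popescu}, the line bundle comes from a line bundle $L$ on $U_S$, for some smooth $R$-algebra $S$ with a map $S\to R_\sharp$.
Let $\p\subset S$ be the preimage of the maximal ideal of $R_\sharp$, and take a maximal ideal $\q\supset\p$.
Since $\q$ contains $\m$ and $k$ is algebraically closed, $S/\q=k$.
Hence the completion of $S_\q$ is isomorphic to $R[[s_1,\dots,s_d]]$.
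Let $L_0\in\Pic(U)$ be the restriction of $L$ to $s_1=\dots=s_d=0$.
By Lemmas \ref{series} and \ref{descent}, $L$ and $L_0$ become isomorphic over $S_\q$.
The map $S\to R_\sharp$ factors through $S_\q$, so we are done.
\end{proof}

Let $(L_n)$ be a sequence of line bundles on $U$ with presentations of the same type, and let $\Xi_n$ be their matrices.
The limit $\Xi_\sharp$ of $(\Xi_n)$ satisfies the equations in Remark \ref{operations} (3).
Thus it is the matrix of a presentation, of the same type, of a line bundle $L_\sharp$ on $U_{R_\sharp}$.

The following proposition is the key step.
Its proof adapts the adic approximation of complexes (\cite{Eis}, \cite[\S 3]{CdJ}) to a limit which is defined only over $R_\sharp$.

\begin{prop}\label{continuity}
If $L_\sharp$ is trivial, then $L_n$ is trivial for almost all $n$.
\end{prop}

\begin{proof}
Let $(\Phi_n,\Psi_n)$ and $(\Phi_\sharp,\Psi_\sharp)$ be the complexes \eqref{complex} attached to $\Xi_n$ and $\Xi_\sharp$.
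Then $\Phi_\sharp$ is the limit of the sequence $(\Phi_n)$ in the finite module $\Hom_R(M_0,M_1)$, and similarly for $\Psi_\sharp$.
By Lemma \ref{exact}, $\Ker\Psi_\sharp=\Img\Phi_\sharp$.

First, we show that there is an integer $\kappa\geq0$ such that, for almost all $n$,
\begin{equation}\label{uniform}
\Ker\Psi_n\cap\m^{i+\kappa}M_1\subset\Phi_n(\m^iM_0)\qquad\text{for all $i\geq0$.}
\end{equation}
By the Artin--Rees lemma over $R_\sharp$, we can choose $\kappa$ so that
\begin{align*}
\Img\Phi_\sharp\cap\m^{i+\kappa}M_{1,\sharp}&\subset\Phi_\sharp(\m^iM_{0,\sharp}),\\
\Img\Psi_\sharp\cap\m^{i+\kappa}M_{2,\sharp}&\subset\Psi_\sharp(\m^iM_{1,\sharp})
\end{align*}
for all $i\geq0$.
Suppose that $w\in\m^{i+\kappa}M_{1,\sharp}$ and $\Psi_\sharp(w)\in\m^{i+2\kappa+1}M_{2,\sharp}$.
Then $\Psi_\sharp(w)=\Psi_\sharp(w')$ for some $w'\in\m^{i+\kappa+1}M_{1,\sharp}$, and $w-w'\in\Img\Phi_\sharp$.
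Therefore
\begin{equation}\label{step}
w\in\Phi_\sharp(\m^iM_{0,\sharp})+\m^{i+\kappa+1}M_{1,\sharp}.
\end{equation}

In order to transfer this statement for all $i$ at once, put $\Lambda=R/\m^{2\kappa+1}$ and
\[
T(M)=\bigoplus_{i\geq0}\m^iM/\m^{i+2\kappa+1}M
\]
for an $R$-module $M$.
Then $T=T(R)$ is a $\Lambda$-algebra of finite type.
If $M$ is finite, then $T(M)$ is a finite $T$-module, and $T(M_\sharp)=T(M)\otimes_\Lambda\Lambda^*$ by the flatness of $R_\sharp$.
Letting $\m$ act in degree zero, we can rewrite \eqref{step} as
\begin{equation}\label{graded}
\Ker T(\Psi_\sharp)\cap\m^\kappa T(M_{1,\sharp})\subset\Img T(\Phi_\sharp)+\m^{\kappa+1}T(M_{1,\sharp}).
\end{equation}
Now take the base change along $T\otimes_\Lambda\Lambda^*\to T^*$, which is flat by Lemma \ref{flat}.
It turns $T(M_\sharp)$ into $T(M)^*$.
It turns $T(\Phi_\sharp)$ into the ultraproduct of the maps $T(\Phi_n)$, as one sees by writing the $\Phi_n$ in terms of fixed generators of $\Hom_R(M_0,M_1)$, and similarly for $\Psi$.
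Kernels, images, finite sums and intersections, and multiplication by $\m$ commute with both flat base change and ultraproducts.
Hence \eqref{graded} implies
\[
\Ker T(\Psi_n)\cap\m^\kappa T(M_1)\subset\Img T(\Phi_n)+\m^{\kappa+1}T(M_1)
\]
for almost all $n$.
For such $n$ and any $i$, every $w\in\Ker\Psi_n\cap\m^{i+\kappa}M_1$ can be written as $\Phi_n(v)+w'$ with $v\in\m^iM_0$ and $w'\in\m^{i+\kappa+1}M_1$.
Again $\Psi_n(w')=0$.
Repeating this and using the completeness of $M_0$, we obtain \eqref{uniform}.

Next, we construct trivializations.
Since $U$ is not empty, we may assume that $c_1\neq0$.
By Nakayama's lemma and Krull's intersection theorem, there is $N$ with
\begin{equation}\label{krull}
c_1\notin\m c_1+\m^NB_{2m}.
\end{equation}
Write $\Xi_n=a_nb_n^{\mathsf T}$ and $\Xi_\sharp=a_\sharp b_\sharp^{\mathsf T}$.
Choose sections $\varphi$ of $L_\sharp^{-1}$ and $\psi$ of $L_\sharp$ with $\varphi\psi=1$.
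The elements $a_\sharp\varphi$ and $b_\sharp\psi$ of $M_{0,\sharp}$ are limits of sequences $(e_n)$ and $(f_n)$ in $M_0$.
Since $\Phi_\sharp(a_\sharp\varphi)=0$ and $(b_\sharp\psi)^{\mathsf T}P_1(a_\sharp\varphi)=c_1$, we have
\[
\Phi_n(e_n)\in\m^{N+\kappa}M_1,\qquad f_n^{\mathsf T}P_1e_n\equiv c_1\mod\m^NB_{2m}
\]
for almost all $n$.
Applying \eqref{uniform} to $\Phi_n(e_n)$, we see that $e_n$ is congruent modulo $\m^NM_0$ to an element of $\Ker\Phi_n$.
By Lemma \ref{exact}, this element is $a_n\varphi_n$ for some $\varphi_n\in H^0(U,L_n^{-1})$.
The same argument for the presentations of $L_n^{-1}$ shows that, for almost all $n$, $f_n$ is congruent modulo $\m^NM_0$ to $b_n\psi_n$ for some $\psi_n\in H^0(U,L_n)$.
Consequently,
\[
\varphi_n\psi_nc_1\equiv c_1\mod\m^NB_{2m}.
\]
By \eqref{krull}, $\varphi_n\psi_n$ is a unit of $R$, so $L_n$ is trivial.
\end{proof}

\begin{cor}\label{bounded finite}
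Every bounded subset of $\Pic(U)$ is finite.
\end{cor}

\begin{proof}
Otherwise, there are pairwise non-isomorphic line bundles $L_n$ $(n\geq1)$ with presentations of the same type.
By Lemma \ref{constant}, the limit $L_\sharp$ is the pullback of some $L_0\in\Pic(U)$.
Take the Kronecker product with a fixed presentation of $L_0^{-1}$.
This gives presentations of the $L_n\otimes L_0^{-1}$ of one type, and their limit is a presentation of the trivial line bundle $L_\sharp\otimes L_0^{-1}$.
By Proposition \ref{continuity}, $L_n\simeq L_0$ for almost all $n$, which is a contradiction.
\end{proof}

\subsection{Finite covers}
It remains to produce presentations of a fixed type.
We find them on $Y$ by Fujita vanishing, and bring them down to $U$ by local splittings of $\pi_*\cO_Y$.

\begin{thm}[Theorem \ref{finite}]\label{finite'}
Let $\pi\colon Y\to W$ be a finite morphism which is faithfully flat over $U$.
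Then there are only finitely many $L\in\Pic(U)$ such that $\pi^*L$ extends to a line bundle $\cN$ on $Y$ which is numerically trivial on $Y_k$.
\end{thm}

\begin{proof}
There is a flat local map from $R$ to a complete Noetherian local ring with algebraically closed residue field.
The assumptions are preserved by this base change, and it is injective on $\Pic(U)$ by Lemma \ref{descent}.
Thus we may assume that $R$ is complete and $k$ is algebraically closed.
By Corollary \ref{bounded finite}, it suffices to prove that the set in question is bounded.

First, we work on $Y$.
Put $\delta=\dim Y_k$, and take $m_0\geq1$ as in Theorem \ref{keeler} (2) for the sheaves $\cO_Y$, $\m\cO_Y$ and $\cO_{Y_k}$.
Set
\[
m_1=m_0+\delta,\qquad m_2=m_0+(\delta+1)m_1.
\]
Let $\cN$ be any line bundle on $Y$ which is numerically trivial on $Y_k$.
Then $\cN(m_1)|_{Y_k}$ is globally generated by Castelnuovo--Mumford regularity.
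Since $k$ is infinite, it has $\delta+1$ sections without common zero.
They lift to sections $\sigma_0,\dots,\sigma_\delta$ of $\cN(m_1)$, which have no common zero because $Y$ is proper over $R$.
Their Koszul complex, twisted by $\cO_Y(m_2)$, is exact.
Its terms are direct sums of the sheaves $\cN^{-j}(m_2-jm_1)$ with $0\leq j\leq\delta+1$, and these have no higher cohomology.
Therefore, for every $z\in H^0(W,\cO_W(1))$, we can write
\begin{equation}\label{koszul}
\pi^*z^{m_2}=\sum_{i=0}^\delta\sigma_i\tau_i,\qquad\tau_i\in H^0(Y,\cN^{-1}(m_2-m_1)).
\end{equation}

Next, we make some choices on $U$ which do not depend on $L$.
The sheaf of algebras $\cE=(\pi_*\cO_Y)|_U$ is locally free, and its section $1$ vanishes nowhere.
Choose generating sections $\varepsilon_1,\dots,\varepsilon_h$ of $\cE(l)$ for some $l\geq0$.
Fix a point $x\in U$.
The surjection $\cO_U(-l)^h\to\cE$ splits near $x$.
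Since $\cO_U(1)$ is ample, we can clear denominators, and find $l'\geq l$, a section $g\in B_{l'}$ not vanishing at $x$, and maps $\lambda_\alpha\colon\cE\to\cO_U(l'-l)$ such that
\[
g\cdot\mathrm{id}_\cE=\sum_{\alpha=1}^h\varepsilon_\alpha\lambda_\alpha.
\]
We also choose a map $\theta\colon\cE\to\cO_U(l'')$ with $l''\geq 0$ and a section $z\in H^0(W,\cO_W(1))$ such that $\theta(1)$ and $z$ do not vanish at $x$.

Now suppose that $\cN$ extends $\pi^*L$.
By the projection formula, $\sigma_i$ and $\tau_i$ give sections of $\cE\otimes L(m_1)$ and $\cE\otimes L^{-1}(m_2-m_1)$.
Multiplying \eqref{koszul} by $g^2$ and applying $\theta$, we obtain
\begin{equation}\label{identity}
\theta(1)g^2z^{m_2}=\sum_{i,\alpha,\beta}\lambda_\alpha(\sigma_i)\cdot\bigl(\lambda_\beta(\tau_i)\,\theta(\varepsilon_\alpha\varepsilon_\beta)\bigr).
\end{equation}
The right-hand side is a sum of $(\delta+1)h^2$ products of a section of a twist of $L$ and a section of a twist of $L^{-1}$.
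The twists and the left-hand side are independent of $L$, and the left-hand side does not vanish at $x$.

Take finitely many points $x_1,\dots,x_t$ for which the left-hand sides of \eqref{identity} have no common zero on $U$.
Multiplying the factors in each identity by powers of the corresponding $z$, we may assume that they are sections of $L(m)$ and $L^{-1}(m)$ for a single $m$.
This does not change the zero sets of the left-hand sides, which we now call $c_1,\dots,c_t$.
List all the first factors in a vector $a$ and all the second factors in a vector $b$, and let $P_j$ be the diagonal matrix which selects the terms of the $j$-th identity.
This is a presentation of $L$ whose type does not depend on $L$.
\end{proof}

\section{Class groups}

We now combine Proposition \ref{model} and Theorem \ref{finite'}.

\begin{lem}\label{local finite}
Let $A$ be a $1$-rational domain and $G\subset\Div(\Spec A)$ the subgroup in Proposition \ref{model}.
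Then the image of $G$ in $\Cl(A_\p)$ is finite for every prime $\p$.
\end{lem}

\begin{proof}
Put $R=A_\p$.
By Proposition \ref{model} (1) and (2), Theorem \ref{finite'} applies to $U_R\subset W_R$ and $Y_R\to W_R$.
By Proposition \ref{model} (4), the homomorphism
\[
G\to\Pic(U_R),\qquad D\mapsto\cO_U(D_U)|_{U_R}
\]
has finite image.
If $D$ lies in its kernel, then $D_U$ is the divisor of a rational function on $U_R$.
Since $U_R\to\Spec R$ is an isomorphism over every point of codimension one, $D$ is the divisor of the same function on $\Spec R$.
\end{proof}

\begin{thm}[Theorem \ref{main}]\label{main'}
If $R$ is a $1$-rational local domain, then $\Cl(R)$ is finitely generated.
\end{thm}

\begin{proof}
Apply Proposition \ref{model} to $A=R$.
The map $G\to\Cl(R)$ has finite image by Lemma \ref{local finite}.
Its cokernel is a quotient of the finitely generated group $\Div(\Spec R)/G$.
\end{proof}

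\begin{cor}[Corollary \ref{cor}]\label{cor'}
Let $R$ be an excellent local ring with a dualizing complex.
If $R$ is pseudo-rational, or $F$-rational, or a splinter of positive residue characteristic, then $\Cl(R)$ is finitely generated.
In particular, Conjecture \ref{conj} holds.
\end{cor}

\begin{proof}
The first assertion follows from Lemma \ref{examples} and Theorem \ref{main'}.
For the second, recall that $F$-finite Noetherian rings are excellent and have dualizing complexes, and that strongly $F$-regular rings are $F$-rational.
\end{proof}

\begin{rmk}
Neither assumption in Theorem \ref{main} can be dropped.
Let $R$ be the local ring at the vertex of the section ring of an ample line bundle $H$ on a complex abelian variety $E$ of positive dimension.
Then $\Cl(R)=\Pic(E)/\Z H$ is uncountable.
If $\dim E=1$, then $R$ is Cohen--Macaulay.
If $\dim E\geq2$, then $R$ is regular in codimension two.
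\end{rmk}

\begin{thm}[Theorem \ref{global}]\label{global'}
Let $X$ be a Noetherian excellent integral scheme whose local rings are $1$-rational.
Then the quotient of $\Div(X)$ by the subgroup of $\Q$-Cartier divisors is free of finite rank, and the set of $x\in X$ such that $\cO_{X,x}$ is $\Q$-factorial is open.
\end{thm}

\begin{proof}
The quotient is torsion-free, and it embeds in the product of the corresponding quotients for a finite affine covering of $X$.
For the first assertion, we may therefore assume that $X$ is affine.
Take $G$ as in Proposition \ref{model}.
By Lemma \ref{local finite}, every $D\in G$ has a multiple which is Cartier near any given point.
Since $X$ is quasi-compact, $D$ is $\Q$-Cartier.
Thus the first assertion follows from Proposition \ref{model} (3).

Let $D_1,\dots,D_s$ represent generators of the quotient.
Every Weil divisor on $\Spec\cO_{X,x}$ extends to $X$.
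Hence $\cO_{X,x}$ is $\Q$-factorial if and only if $D_1,\dots,D_s$ are $\Q$-Cartier at $x$, and this is an open condition.
\end{proof}

\end{document}
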